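\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\II}{\mathcal I}
\newcommand{\VV}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\1}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Free field fluctuations for vacant set percolation\\ of random interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

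\begin{abstract}
We determine the fluctuations of the infinite vacant cluster of random
interlacements on $\ZZ^d$, for all $d\ge3$ and all supercritical levels. Its
rescaled density converges to a nonzero multiple of the Gaussian free field. In
particular, its volume in a box of side $N$ is asymptotically normal with
variance of order $N^{d+2}$. For $d=3$ the next term is a multiple of the Wick
square of the field. We also prove central limit theorems on the same scale for
the number of vacant clusters and the number of independent vacant cycles. These
hold at every level, including the critical one.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Central limit theorems in percolation}

Let $\VV$ be a stationary random subset of $\ZZ^d$ and let
$\Lambda_N=\{0,\dots,N-1\}^d$. Two basic statistics of $\VV$ are
\[
 V_N=\#\{x\in\Lambda_N: x\text{ lies in an infinite component of }\VV\}
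\]
and the number $K_N$ of connected components of $\VV\cap\Lambda_N$. For
Bernoulli percolation, $K_N$ has Gaussian fluctuations of order $N^{d/2}$, and so
does $V_N$ in the supercritical phase \cite{CG84,Zha01,Pen01}. The martingale
proofs in \cite{Zha01,Pen01} cover $K_N$ at the critical point too. They need
only that the effect of changing one site converges as the box grows.

The situation is different when correlations decay like $|x|^{2-d}$. Even a sum
of local variables can then have variance of order $N^{d+2}$, and non-Gaussian
limits occur \cite{DM79,Taq79}. For level sets of the discrete Gaussian free
field, McAuley and Muirhead \cite{MM25} obtained limit theorems for the cluster
count at non-critical levels. Their proof uses the Wiener chaos expansion.

The other standard model with these correlations is the vacant set of random
interlacements \cite{Szn10}. Its phase transition is now known to be sharp, and
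its finite clusters are known to be small off criticality \cite{DGRST23,GRS25}.
Sznitman \cite{Szn13} related scaling limits of the occupation times to the free
field. Occupation times are linear in the underlying Poisson process, whereas
$V_N$ and $K_N$ are neither linear nor local. We know of no earlier limit theorem
for their fluctuations. Here we show that both are, to leading order, multiples
of one linear statistic. In the language of particle systems, this is a
Boltzmann--Gibbs principle \cite{BR84}. We give two arguments.

The first applies to observables that are well approximated by local ones. We
bound the chaoses of order at least three by an iterated spectral gap inequality.
The first two chaoses are identified through a covariance estimate for a single
trajectory. All constants are polynomial in the range of the observable, so this
range can grow with $N$.

The second argument assumes no rate of approximation, and therefore reaches the
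critical level. We add a trajectory one site at a time. The resulting increments
form an approximately stationary sequence along the trajectory, and the ergodic
theorem replaces them by their mean.

\subsection{Main results}

Fix $d\ge3$ and $u>0$. Let $P_x$ be the law of simple random walk $(X_n)_{n\ge0}$
started at $x$, and let $X[n,\infty)$ be its range from time $n$ on. Write $g$ for
its Green function and $g_0=g(0)$. For finite $K\subset\ZZ^d$, set
\[
 e_K(y)=\1_K(y)\,P_y\bigl(X[1,\infty)\cap K=\emptyset\bigr),\qquad
 \capa(K)=\sum_ye_K(y).
\]
The interlacement measure $\nu$ lives on two-sided transient paths modulo time
shift. Restrict it to paths that meet $K$, and put time $0$ at the first visit to
$K$. Then the position at time $0$ has distribution $e_K$. Given this position,
the future is a simple random walk, and the past is an independent walk
conditioned not to return to $K$. We often identify a path $w$ with its range.

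Let $\omega$ be a Poisson process of intensity $u\nu$, let $\II$ be the union of
its paths, and put $\VV=\ZZ^d\setminus\II$. We write $\E$, or $\E_u$, for the
expectation. The law of $\II$ is invariant and ergodic under translations
\cite{Szn10}. Let $\theta(u)$ be the probability that the vacant cluster $C(0)$ of
the origin is infinite. There is $u_*\in(0,\infty)$ such that $\theta(u)>0$ for
$u<u_*$ and $\theta(u)=0$ for $u>u_*$ \cite{Szn10,SS09}.

\begin{defn}\label{def:ql}
A function of $A\subset\ZZ^d$ is $r$-local if it depends only on $A\cap B_r$,
where $B_r=[-r,r]^d\cap\ZZ^d$. A measurable function $f$ with $|f|\le1$ is
quasi-local at level $u$ if there are $c,C>0$ and $r$-local functions $f^{(r)}$,
with $|f^{(r)}|\le1$, such that
\begin{equation}\label{e:ql}
 \E|f(\II)-f^{(r)}(\II)|\le Ce^{-r^c},\qquad r=1,2,\dots
\end{equation}
For $m=1,2$ we then set
$a_m(f)=\lim_{r\to\infty}\partial_v^m\E_vf^{(r)}(\II)\big|_{v=u}$.
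\end{defn}

The limits exist by Lemma~\ref{lem:coef}. Let $f_x=f(\II-x)$, and let $n_x$ be the
number of paths of $\omega$ that visit $x$. For $y\in\RR^d$ define
\[
 \Phi^f_N(y)=N^{\frac{d-2}2}\bigl(f_{\lfloor Ny\rfloor}-\E f_0\bigr),\qquad
 \Psi_N(y)=N^{\frac{d-2}2}\bigl(g_0n_{\lfloor Ny\rfloor}-u\bigr).
\]
Let $\Phi$ be the Gaussian free field on $\RR^d$ with covariance $G(y-y')$, where
\[
 G(y)=\tfrac d2\,\Gamma(\tfrac d2-1)\,\pi^{-d/2}|y|^{2-d}.
\]
For $d=3$, its Wick square is denoted by $\wick{\Phi^2}$. Finally, put
\[
 \sigma^2=2\iint_{[0,1]^d\times[0,1]^d}G(y-y')\,dy\,dy',\qquad
 \varepsilon_N=\begin{cases}N^{-1/2},&d=3,\\ N^{-1}(\log N)^C,&d\ge4,\end{cases}
\]
where $C$ depends on $d$ and on the exponent in \eqref{e:ql}.

\begin{thm}\label{thm:main}
Let $f$ be quasi-local at level $u$. Let $\varphi:\RR^d\to\RR$ be bounded,
measurable and compactly supported.
\begin{enumerate}
\item[(i)] For every $\alpha>\frac{d-2}2$, the field $\Phi_N^f$ converges in law to
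$a_1(f)\sqrt{2u}\,\Phi$ in the local H\"older--Besov space
$\mathcal C^{-\alpha}_{\rm loc}(\RR^d)$.
\item[(ii)] The variable $\br{\Phi_N^f,\varphi}$ converges to
$a_1(f)\sqrt{2u}\,\br{\Phi,\varphi}$ in law and with all moments. Moreover,
$\|\br{\Phi_N^f-a_1(f)\Psi_N,\varphi}\|_2\lesssim\varepsilon_N$.
\item[(iii)] If $d=3$, then
\[
 \Bigl(\br{\Psi_N,\varphi},\ \sqrt N\,\br{\Phi_N^f-a_1(f)\Psi_N,\varphi}\Bigr)
 \xrightarrow{\rm law}
 \Bigl(\sqrt{2u}\,\br{\Phi,\varphi},\ u\,a_2(f)\br{\wick{\Phi^2},\varphi}\Bigr).
\]
\end{enumerate}
\end{thm}

Tightness is established in Theorem~\ref{thm:tight}, and the limits are identified
in Section~\ref{sec:fdd}. Our main application is to the infinite cluster.

\begin{thm}\label{thm:cluster}
Let $0<u<u_*$. The indicator of $\{|C(0)|=\infty\}$ is quasi-local at level $u$, so
Theorem~\ref{thm:main} applies to it. Its first coefficient $\theta_1(u)$ satisfies
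$\theta_1(u)\le-\theta(u)/g_0<0$. In particular,
\[
 \frac{V_N-\theta(u)N^d}{N^{(d+2)/2}}\longrightarrow
 \mathcal N\bigl(0,\,u\,\theta_1(u)^2\sigma^2\bigr)
\]
in law and with all moments. The Wasserstein distance between
$(V_N-\E V_N)/\sqrt{\operatorname{Var}V_N}$ and $\mathcal N(0,1)$ is
$O(\varepsilon_N)$.
\end{thm}

Estimate \eqref{e:ql} is not available for cluster observables at $u_*$. We replace
it by a qualitative condition of the kind used by Penrose \cite{Pen01} for
independent sites. Write $\delta_yH(A)=H(A\cup\{y\})-H(A)$.

\begin{defn}\label{def:stab}
A family $H=(H_\Lambda)$ indexed by the cubes of $\ZZ^d$ is stabilising if:
\begin{enumerate}
\item[(a)] $H_\Lambda(A)$ depends only on $A\cap\Lambda$, and
$H_{\Lambda+x}(A+x)=H_\Lambda(A)$;
\item[(b)] $|\delta_yH_\Lambda(A)|$ is bounded uniformly in $y$, $\Lambda$ and $A$;
\item[(c)] for every $A$, the increment $\delta_0H_\Lambda(A)$ has a limit
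$\delta H(A)$ as $\dist(0,\Lambda^c)\to\infty$.
\end{enumerate}
We then set $a_H(u)=\E\otimes E_0\bigl[\delta H(\II\cup X[1,\infty))\bigr]$.
\end{defn}

\begin{thm}\label{thm:stab}
If $H$ is stabilising, then for every $u>0$,
\[
 \frac{H_{\Lambda_N}(\II)-\E H_{\Lambda_N}(\II)}{N^{(d+2)/2}}\longrightarrow
 \mathcal N\bigl(0,\,u\,a_H(u)^2\sigma^2\bigr)
\]
in law and with all moments.
\end{thm}

Let $\kappa(u)=\E_u[\1_{0\in\VV}/|C(0)|]$ be the number of clusters per site. Let
$\beta_N$ be the number of independent cycles of the graph $\VV\cap\Lambda_N$, that
is, edges minus vertices plus components.

\begin{cor}\label{cor:count}
The function $\kappa$ is continuously differentiable on $(0,\infty)$. For every
$u>0$, including $u=u_*$,
\[
 \frac{K_N-\E K_N}{N^{(d+2)/2}}\longrightarrow
 \mathcal N\bigl(0,\,u\,\kappa'(u)^2\sigma^2\bigr)
\]
in law and with all moments. Likewise, $N^{-(d+2)/2}(\beta_N-\E\beta_N)$ converges to
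a centred normal law, whose variance is positive for every $u>0$.
\end{cor}

The limit for $K_N$ is degenerate where $\kappa'$ vanishes, and we do not decide
whether $u_*$ is such a point. Nor do we prove that the second coefficient of the
infinite cluster is nonzero. The following example shows that the second term in
Theorem~\ref{thm:main} can be the leading one.

\begin{prop}\label{prop:sharp}
Let $d=3$, let $e$ be a neighbour of $0$, and put $f(A)=\1\{0\notin A,\ e\in A\}$.
At some level $u>0$ we have $a_1(f)=0$ and $a_2(f)<0$. At that level
$N^{-2}\sum_{x\in\Lambda_N}(f_x-\E f_0)$ has a non-Gaussian limit, and the rate
$N^{-1/2}$ in Theorem~\ref{thm:main}(ii) is attained.
\end{prop}

\subsection*{Notations}

We put $\br x=2+|x|$ for $x\in\ZZ^d$, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$.
Constants $c,C$, and those implicit in $\lesssim$, may depend on $d$, $u$, the
moment exponents, the test function, and the constants in
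Definitions~\ref{def:ql} and~\ref{def:stab}. They never depend on the range $r$ or
on the size of the box.

\subsection*{Organisation of this article}

Section~\ref{sec:pre} collects Poisson inequalities and proves the covariance
estimate for one trajectory. Section~\ref{sec:tight} contains the moment bounds.
Theorems~\ref{thm:main} and~\ref{thm:cluster} are completed in
Section~\ref{sec:fdd}. Section~\ref{sec:stab} treats stabilising functionals, and
Section~\ref{sec:sharp} proves Proposition~\ref{prop:sharp}.

\section{Preliminaries}\label{sec:pre}

\subsection{Spectral gap inequalities for the interlacement process}

For $F=F(\omega)$ put $D_wF=F(\omega+\delta_w)-F(\omega)$, where $\delta_w$ is the
Dirac mass at the path $w$. Let $D^m$ be the iterated difference and $I_m$ the
multiple integral with respect to $\omega-u\nu$. If $F\in L^2$ and $k_m=\E D^mF$,
then by \cite[Chapter~18]{LP18},
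\begin{equation}\label{e:chaos}
 F=\sum_{m\ge0}\frac{I_m(k_m)}{m!},\qquad
 \|F\|_2^2=\sum_{m\ge0}\frac{u^m}{m!}\|k_m\|^2_{L^2(\nu^m)}.
\end{equation}
Let $\TT^{\ge m}F$ be the sum of the terms of order at least $m$. Applying the
isometry to $D^mF$ and using $n!\ge m!(n-m)!$, we get
\begin{equation}\label{e:sg2}
 \|\TT^{\ge m}F\|_2^2\le\frac{u^m}{m!}\int\E|D^mF|^2\,d\nu^m.
\end{equation}

\begin{prop}[{\cite[Proposition~3.8]{KWX24}; see also \cite{KW25}}]\label{prop:sg}
Let $p\ge2$, and let $F\in L^1$ depend only on the paths that meet a fixed finite
set. Then
\[
 \|F-\E F\|_p\lesssim\bigl\|\,\|D_wF\|_p\bigr\|_{L^2(\nu)}
 +\bigl\|\,\|D_wF\|_p\bigr\|_{L^p(\nu)},
\]
with a constant depending only on $p$ and $u$.
\end{prop}

The inequality is stated in \cite{KW25} for a Poisson process on the line. It
applies here because the paths that meet a finite set can be realised as a
measurable image of a Poisson process on an interval.

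\begin{lem}\label{lem:coef}
If $f$ is $r$-local, then $a_m(f)=\int\E D^mf_0\,d\nu^m$. If $f$ satisfies
\eqref{e:ql}, then $a_1(f)$ and $a_2(f)$ exist, do not depend on the approximating
sequence, and satisfy $|a_m(f)-a_m(f^{(r)})|\lesssim e^{-r^c/4}$.
\end{lem}

\begin{proof}
Let $f$ be $r$-local. Only the paths meeting $B_r$ matter, and their number is
Poisson with mean $u\capa(B_r)$. Differentiating the Poisson weights gives
\[
 \partial_u^m\E_uf_0=\int\E D^mf_0\,d\nu^m.
\]
The integrand is supported on a set of measure $\capa(B_r)^m$. By Cauchy--Schwarz
and \eqref{e:chaos}, the integral is at most
$\sqrt{m!}\,(\capa(B_r)/u)^{m/2}\|f_0\|_2$ in absolute value. Applied to
$f^{(r+1)}-f^{(r)}$, this bound is $O(r^Ce^{-r^c/2})$, which we sum over $r$. The
same bound compares two approximating sequences.
\end{proof}

\subsection{Covariance along one trajectory}

By \cite[Theorem~4.3.1]{LL10}, $g(x)=G(x)+O(|x|^{-d})$. Hence the discrete
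derivatives of $g$ satisfy
\begin{equation}\label{e:green}
 |\nabla^jg(x)|\lesssim\br x^{2-d-j},\qquad j=0,1,2.
\end{equation}
Let $T_S$ be the time the walk spends in a finite set $S$. Rearrangement gives
$E_yT_S\lesssim|S|^{2/d}$, and the Markov property then gives
\begin{equation}\label{e:time}
 \sup_yE_yT_S^p\lesssim|S|^{2p/d},\qquad p\ge1.
\end{equation}
A cube $\Lambda$ of side $M$ has capacity $O(M^{d-2})$. Therefore
\begin{equation}\label{e:trace}
 \int|w\cap\Lambda|^p\,\nu(dw)\lesssim M^{d-2+2p}.
\end{equation}

For a local function $a$ with $a(\emptyset)=0$, write $a_x(w)=a(w-x)$ and
$\nu(a)=\int a(w)\,\nu(dw)$. The next lemma says that centring both functions
improves their correlation by two powers of the distance.

\begin{lem}\label{lem:two}
Let $a,b$ be $r$-local, bounded by $1$, and zero at $\emptyset$. Then
\begin{equation}\label{e:two0}
 |\nu(a\,b_x)|\lesssim r^C\br x^{2-d}.
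\end{equation}
If in addition $\nu(a)=\nu(b)=0$, then
\begin{equation}\label{e:two2}
 |\nu(a\,b_x)|\lesssim r^C\br x^{-d}\log\br x.
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta$ be the generator of the walk. Put
\[
 U_a(z,A)=E_z\,a\bigl(A\cup X[0,\infty)\bigr)-a(A)
\]
and
\[
 \Gamma(U,U')(z)=\frac1{2d}\sum_{z'\sim z}(U(z')-U(z))(U'(z')-U'(z)).
\]
The functions $\chi_K(A)=\1\{A\cap K\ne\emptyset\}$, with $K$ finite, span the
local functions vanishing at $\emptyset$. Let $h_K=g*e_K$ be the probability of
hitting $K$. Then
\begin{equation}\label{e:basis}
 U_{\chi_K}(\cdot,A)=(1-\chi_K(A))\,h_K.
\end{equation}

\emph{Step 1: gradient bounds.} The function $U_a(\cdot,A)$ is bounded by $2$,
harmonic outside $B_r$, and tends to zero at infinity. It therefore equals
$g*\mu_A$, where $\mu_A=-\Delta U_a(\cdot,A)$ is supported in $B_r$ and
$|\mu_A|\le4$. Furthermore $\sum_y\mu_\emptyset(y)=\nu(a)$. Indeed, both sides are
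linear in $a$, and both equal $\capa(K)$ when $a=\chi_K$.

Since $\br z\lesssim r\br{z-y}$ for $y\in B_r$, estimate \eqref{e:green} gives
\begin{equation}\label{e:grad1}
 |\nabla U_a(z,A)|\lesssim r^C\br z^{1-d}.
\end{equation}
Suppose that $\nu(a)=0$. If $A$ misses $B_r$, then $\mu_A=\mu_\emptyset$ has total
mass zero, and we can use the second differences of $g$. Thus
\begin{equation}\label{e:grad2}
 |\nabla U_a(z,A)|\lesssim r^C\bigl(\br z^{-d}+\br z^{1-d}\chi_{B_r}(A)\bigr).
\end{equation}

\emph{Step 2: an identity.} Write $R=X[0,\infty)$. For all local $a,b$ vanishing
at $\emptyset$, we claim that
\begin{equation}\label{e:id}
 \nu(ab)=\sum_zE_z\bigl[\Gamma\bigl(U_a(\cdot,R),U_b(\cdot,R)\bigr)(z)\bigr].
\end{equation}
The series converges absolutely by \eqref{e:grad1}. By bilinearity we may take
$a=\chi_K$ and $b=\chi_{K'}$. Put $J=K\cup K'$. Off $J$, both $h_K$ and $h_{K'}$ are
harmonic, so $\Gamma(h_K,h_{K'})=\Delta(h_Kh_{K'})$ there. On $J$ we have $h_J=1$.
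By \eqref{e:basis}, the right side of \eqref{e:id} is
\[
 \sum_z(1-h_J(z))\,\Delta(h_Kh_{K'})(z)=\sum_ye_J(y)\,h_K(y)h_{K'}(y).
\]
Here we summed by parts. The boundary terms on $B_n$ are $O(n^{d-1}n^{3-2d})$ and
vanish in the limit. For $y\in J$, one of $h_K(y)$ and $h_{K'}(y)$ equals $1$, so
their product is the probability of hitting both sets. The last sum is therefore
$\nu(\chi_K\chi_{K'})$, which proves \eqref{e:id}.

\emph{Step 3: summation.} Apply \eqref{e:id} to $a$ and $b_x$. Together with
\eqref{e:grad1} and $\sum_z\br z^{1-d}\br{z-x}^{1-d}\lesssim\br x^{2-d}$, it gives
\eqref{e:two0}.

For \eqref{e:two2}, let $\chi=\chi_{B_r}(R)$ and $\chi'=\chi_{x+B_r}(R)$. A union
bound and the strong Markov property give
\begin{gather*}
 E_z\chi\lesssim r^C\br z^{2-d},\qquad E_z\chi'\lesssim r^C\br{z-x}^{2-d},\\
 E_z[\chi\chi']\lesssim r^C\bigl(\br z^{2-d}+\br{z-x}^{2-d}\bigr)\br x^{2-d}.
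\end{gather*}
Insert \eqref{e:grad2} into \eqref{e:id}. Using $3-2d\le-d$ and the symmetry
$z\mapsto x-z$, we find
\[
 |\nu(a\,b_x)|\lesssim r^C\sum_z\br z^{-d}\br{z-x}^{-d}
 +r^C\br x^{2-d}\sum_z\br z^{-d}\br{z-x}^{1-d}.
\]
The two sums are $O(\br x^{-d}\log\br x)$ and $O(\br x^{1-d}\log\br x)$
respectively. This proves \eqref{e:two2}.
\end{proof}

Our reference function is $\pi(w)=g_0\1\{0\in w\}$. We have $\capa\{0\}=1/g_0$ and
$\capa\{0,x\}=2/(g_0+g(x))$. Hence $\nu(\pi)=1$ and
\begin{equation}\label{e:rho}
 \rho(x):=\nu(\pi\,\pi_x)=\frac{2g_0\,g(x)}{g_0+g(x)}\sim2G(x)
 \qquad(|x|\to\infty).
\end{equation}

\section{Tightness}\label{sec:tight}

\begin{thm}\label{thm:tight}
If $f$ is quasi-local at level $u$, then $(\Phi_N^f)_{N\ge1}$ is tight in
$\mathcal C^{-\alpha}_{\rm loc}(\RR^d)$ for every $\alpha>\frac{d-2}2$.
\end{thm}

We use the following consequence of the criterion of Furlan and Mourrat. Write
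$\varphi_y^\lambda=\lambda^{-d}\varphi((\cdot-y)/\lambda)$.

\begin{lem}[\cite{FM17}]\label{lem:FM}
Let $(Z_N)$ be random distributions on $\RR^d$ and let $\gamma>0$. Suppose that, for
every $p<\infty$ and every continuous compactly supported $\varphi$,
\[
 \sup_N\ \sup_{y\in\RR^d}\ \sup_{0<\lambda\le1}
 \lambda^{\gamma}\|\br{Z_N,\varphi^\lambda_y}\|_p<\infty.
\]
Then $(Z_N)$ is tight in $\mathcal C^{-\alpha}_{\rm loc}(\RR^d)$ for every
$\alpha>\gamma$.
\end{lem}

We obtain these bounds by interpolating a precise $L^2$ estimate with a crude
estimate for a higher moment. Kong and Wang \cite{KW25} use such an interpolation,
together with spectral gap bounds on chaos tails, for functions of Poisson moving
averages.

Throughout this section $M\ge2$, and $\psi:\ZZ^d\to[-1,1]$ is supported in a cube
of side $M$. Set
\[
 S(f,\psi)=\sum_x\psi(x)(f_x-\E f_0),\qquad
 L_m(\psi)=I_m\Bigl(\sum_x\psi(x)\pi_x^{\otimes m}\Bigr).
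\]
Note that $L_1(\psi)=\sum_x\psi(x)(g_0n_x-u)$. All bounds below are uniform in
$\psi$.

\begin{lem}\label{lem:L2}
If $f$ is quasi-local at level $u$, then
\[
 \bigl\|S(f,\psi)-a_1(f)L_1(\psi)-\tfrac12a_2(f)L_2(\psi)\bigr\|_2
 \lesssim M^{d/2}(\log M)^C.
\]
\end{lem}

\begin{proof}
First let $f$ be $r$-local with $|f|\le1$. We prove the bound
$Cr^CM^{d/2}\log M$. Put $k_m=\E D^mf_0$. This kernel is bounded by $2^m$. In each
variable it is $r$-local and vanishes at $\emptyset$.

For the first chaos, $k=k_1-a_1(f)\pi$ satisfies $\nu(k)=0$ and $|k|\lesssim r^C$.
By \eqref{e:two2},
\[
 \Bigl\|I_1\Bigl(\sum_x\psi(x)k_x\Bigr)\Bigr\|_2^2
 \le u\sum_{x,y}|\psi(x)\psi(y)\,\nu(k_xk_y)|\lesssim r^CM^d(\log M)^2.
\]

For the second chaos, put $\bar k(w')=\int k_2(w,w')\,\nu(dw)$. Then
$\nu(\bar k)=a_2(f)$ and
\[
 k_2-a_2(f)\,\pi\otimes\pi
 =\bigl(k_2-\pi\otimes\bar k\bigr)+\pi\otimes\bigl(\bar k-a_2(f)\pi\bigr).
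\]
Let $k$ now denote either term on the right, and let $k_x$ be its translate in both
variables. It is $O(r^C)$, and its integral in one of the variables vanishes for
every value of the other. Apply \eqref{e:two2} in that variable. The other path
must meet both $B_r$ and $x+B_r$, and we apply \eqref{e:two0} to it. This gives
\[
 |\br{k,k_x}_{L^2(\nu^2)}|\lesssim r^C\br x^{2-2d}\log\br x,
\]
which is summable in $x$. The error in the second chaos thus has variance
$O(r^CM^d)$.

Finally, $|D^3f_x|\le8$, and $D^3f_x$ vanishes unless all three paths meet $x+B_r$.
By \eqref{e:sg2}, \eqref{e:two0} and $3(d-2)\ge d$,
\[
 \|\TT^{\ge3}S(f,\psi)\|_2^2
 \lesssim r^C\sum_{x,y}|\psi(x)\psi(y)|\br{x-y}^{3(2-d)}\lesssim r^CM^d\log M.
\]
This completes the local case.

For quasi-local $f$, apply the local bound to $f^{(r)}$ with
$r=\lceil(\log M)^{2/c}\rceil$. For every $p<\infty$, \eqref{e:ql} yields
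\begin{equation}\label{e:approx}
 \|S(f,\psi)-S(f^{(r)},\psi)\|_p\lesssim M^de^{-(\log M)^2/p}\lesssim1.
\end{equation}
Since $\|L_m(\psi)\|_2\lesssim M^d$, Lemma~\ref{lem:coef} shows that replacing
$a_m(f^{(r)})$ by $a_m(f)$ also costs $O(1)$.
\end{proof}

By \eqref{e:rho}, the quantity
$\|L_2(\psi)\|_2^2=2u^2\sum_{x,y}\psi(x)\psi(y)\rho(x-y)^2$ is $O(M^4)$ for $d=3$
and $O(M^d\log M)$ for $d\ge4$. Lemma~\ref{lem:L2} therefore implies
\begin{equation}\label{e:BG}
 \|S(f,\psi)-a_1(f)L_1(\psi)\|_2\lesssim\varepsilon_MM^{\frac{d+2}2}.
\end{equation}

\begin{lem}\label{lem:LP}
Let $f$ be quasi-local at level $u$. For every $2\le P<\infty$,
\[
 \|L_1(\psi)\|_P\lesssim M^{\frac{d+2}2},\qquad
 \|S(f,\psi)\|_P\lesssim M^{\frac{d+2}2}(\log M)^C.
\]
\end{lem}

\begin{proof}
Let $\Lambda$ be a cube of side $M$, and let $F$ depend only on the paths meeting
$\Lambda$. Since $2+\frac{d-2}P\le\frac{d+2}2$, Proposition~\ref{prop:sg} and
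\eqref{e:trace} show that
\begin{equation}\label{e:lip}
 |D_wF|\le b\,|w\cap\Lambda|\ \text{ for all }w
 \quad\Longrightarrow\quad\|F-\E F\|_P\lesssim b\,M^{\frac{d+2}2}.
\end{equation}
This applies to $L_1(\psi)$ with $b=g_0$. It also applies to $S(f^{(r)},\psi)$ with
$b=2|B_r|$ and a cube of side $M+2r$. Choose $r$ as in \eqref{e:approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Fix $2\le p<P<\infty$. H\"older's inequality, \eqref{e:BG} and Lemma~\ref{lem:LP}
give some $c>0$ such that
\[
 \|S(f,\psi)-a_1(f)L_1(\psi)\|_p\lesssim M^{\frac{d+2}2-c}.
\]
Adding back the linear term, we obtain a bound without logarithms:
\begin{equation}\label{e:Lp}
 \|S(f,\psi)\|_p\lesssim M^{\frac{d+2}2}.
\end{equation}
Suppose that $\lambda N\ge1$. Up to a constant factor,
$\br{\Phi_N^f,\varphi_y^\lambda}$ equals
$N^{\frac{d-2}2}(\lambda N)^{-d}S(f,\psi)$ for some $\psi$ with
$M\lesssim\lambda N$. By \eqref{e:Lp}, its $L^p$ norm is
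$O(\lambda^{-\frac{d-2}2})$. If $\lambda N<1$, the same bound follows from
$|\Phi_N^f|\le2N^{\frac{d-2}2}$. Lemma~\ref{lem:FM} concludes the proof.
\end{proof}

\section{Convergence of finite-dimensional distributions}\label{sec:fdd}

By Lemma~\ref{lem:L2}, it remains to study $L_1$ and $L_2$. All test functions in
this section are bounded, measurable and compactly supported. Put
\[
 \pi^N_y=N^{\frac{d-2}2}\pi_{\lfloor Ny\rfloor},\qquad
 G_N(y,y')=\nu(\pi_y^N\pi_{y'}^N).
\]
For $y\ne y'$, \eqref{e:rho} gives
\begin{equation}\label{e:kernel}
 G_N(y,y')\to2G(y-y'),\qquad 0\le G_N(y,y')\lesssim|y-y'|^{2-d}.
\end{equation}

\subsection{The first chaos}

\begin{prop}\label{prop:first}
The variables $\br{\Psi_N,\varphi}$ converge in law to
$\sqrt{2u}\,\br{\Phi,\varphi}$, jointly for finitely many test functions.
\end{prop}

\begin{proof}
By linearity, one test function suffices. We have $\br{\Psi_N,\varphi}=I_1(h_N)$
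with $h_N=\int\varphi(y)\pi_y^N\,dy$. By \eqref{e:kernel} and dominated convergence,
$\nu(h_N^2)\to2\E\br{\Phi,\varphi}^2$. By \eqref{e:trace},
\begin{equation}\label{e:lyap}
 \nu(|h_N|^p)\lesssim N^{-(d-2)(p-2)/2}.
\end{equation}
Taking $p=3$, we see that
\[
 \log\E e^{itI_1(h_N)}=u\int(e^{ith_N}-1-ith_N)\,d\nu
 \longrightarrow-ut^2\,\E\br{\Phi,\varphi}^2.\qedhere
\]
\end{proof}

\subsection{The second chaos in dimension three}

\begin{prop}\label{prop:second}
Let $d=3$ and $J_N=I_2\bigl(\int\varphi(y)(\pi_y^N)^{\otimes2}\,dy\bigr)$. Then $J_N$
converges in law to $2u\br{\wick{\Phi^2},\varphi}$, jointly with the variables in
Proposition~\ref{prop:first}.
\end{prop}

\begin{proof}
Partition $\RR^3$ into cubes $Q$ of side $s$, and let $Q_y$ be the cube containing
$y$. A cube written in place of a point denotes the average over that cube. Set
\[
 J_N^s=\sum_Q\Bigl(\int_Q\varphi\Bigr)I_2\bigl((\pi_Q^N)^{\otimes2}\bigr),\qquad
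 J^s=2u\sum_Q\Bigl(\int_Q\varphi\Bigr)\bigl(\Phi_Q^2-\E\Phi_Q^2\bigr).
\]
For $h=\pi_Q^N$, the product formula reads
\[
 I_2(h^{\otimes2})=I_1(h)^2-u\nu(h^2)-I_1(h^2).
\]
The last term has variance $u\nu(h^4)$, which tends to zero by \eqref{e:lyap}. For
fixed $s$, Proposition~\ref{prop:first} thus gives $J_N^s\to J^s$ in law, jointly
with the first chaos.

By the isometry, $\E|J_N-J_N^s|^2$ equals
\[
 2u^2\iint\varphi(y)\varphi(y')
 \bigl[G_N(y,y')^2-2G_N(Q_y,y')^2+G_N(Q_y,Q_{y'})^2\bigr]\,dy\,dy'.
\]
In dimension three, $|y-y'|^{-2}$ is locally integrable. By \eqref{e:kernel}, the
limit as $N\to\infty$ is the same expression with $2G$ in place of $G_N$. That
expression equals $\E|2u\br{\wick{\Phi^2},\varphi}-J^s|^2$. It tends to zero as
$s\to0$, because the averages of $G(y-y')$ converge in $L^2_{\rm loc}$. Letting
$N\to\infty$ and then $s\to0$ proves the proposition.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:cluster}}

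\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $|\varphi|\le1$. Let $\psi(x)$ be the average of $\varphi$ over
$(x+[0,1)^d)/N$. Then
\[
 \br{\Phi_N^f,\varphi}=N^{-\frac{d+2}2}S(f,\psi),\qquad
 \br{\Psi_N,\varphi}=N^{-\frac{d+2}2}L_1(\psi).
\]
Part (ii) follows from \eqref{e:BG}, Proposition~\ref{prop:first} and the moment
bound \eqref{e:Lp}. Part (i) follows from (ii) and Theorem~\ref{thm:tight}. For
$d=3$ we have $J_N=N^{-2}L_2(\psi)$, so Lemma~\ref{lem:L2} gives
\[
 \bigl\|\sqrt N\,\br{\Phi_N^f-a_1(f)\Psi_N,\varphi}-\tfrac12a_2(f)J_N\bigr\|_2
 \lesssim N^{-1/2}(\log N)^C.
\]
Part (iii) now follows from Proposition~\ref{prop:second}.
\end{proof}

The following estimate is the only percolation input needed for
Theorem~\ref{thm:cluster}.

\begin{prop}[Goswami, Rodriguez and Shulzhenko \cite{GRS25}]\label{prop:GRS}
For $d\ge3$ and $0<u<u_*$, there are $c,C>0$ such that, for all $x\in\ZZ^d$,
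\[
 \PP\bigl(x\in C(0),\ |C(0)|<\infty\bigr)\le Ce^{-|x|^c}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Let $f$ be the indicator that $C(0)$ is infinite. Let $f^{(r)}$ be the indicator
that $C(0)$ contains a site $x$ with $|x|_\infty=r$. This function is $r$-local.
Proposition~\ref{prop:GRS} and a union bound give \eqref{e:ql}, with a smaller $c$.

Adding a path cannot increase $f^{(r)}$, and a path through $0$ makes it vanish. By
Lemma~\ref{lem:coef},
\[
 a_1(f^{(r)})\le-\nu(\{w:0\in w\})\,\E f^{(r)}(\II)\le-\theta(u)/g_0.
\]
Letting $r\to\infty$ gives the bound on $\theta_1(u)$. The limit theorem is
Theorem~\ref{thm:main}(ii) with $\varphi=\1_{[0,1)^d}$.

For the rate, we use \cite[Corollary~3.4]{PSTU10}: if $u\nu(h^2)=1$, then the
Wasserstein distance from $I_1(h)$ to $\mathcal N(0,1)$ is at most $u\nu(|h|^3)$.
By \eqref{e:lyap}, the standardised variable $L_1(\1_{\Lambda_N})$ is within
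$O(N^{-(d-2)/2})$ of $\mathcal N(0,1)$. By \eqref{e:BG} and $\theta_1(u)\ne0$, the
standardisations of $V_N$ and $\theta_1(u)L_1(\1_{\Lambda_N})$ differ by
$O(\varepsilon_N)$ in $L^2$.
\end{proof}

\begin{rmk}
On any open interval where the constants in Proposition~\ref{prop:GRS} are locally
uniform, so is the convergence in Lemma~\ref{lem:coef}. The two coefficients of the
infinite cluster are then $\theta'(u)$ and $\theta''(u)$. The proofs above do not
use this.
\end{rmk}

\section{Limit theorems at every level}\label{sec:stab}

\subsection{Proof of Theorem~\ref{thm:stab}}

Write $\Lambda=\Lambda_N$, $a=a_H(u)$ and $F=H_\Lambda(\II)-aL_1(\1_\Lambda)$. We
will show that
\begin{equation}\label{e:goal}
 \operatorname{Var}F=o(N^{d+2}).
\end{equation}
Convergence in law then follows from Proposition~\ref{prop:first}. The moments
converge because $|D_wH_\Lambda(\II)|\lesssim|w\cap\Lambda|$, so that \eqref{e:lip}
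applies.

In this proof $E_y$ averages over both $\II$ and an independent walk from $y$. Let
$w$ be a path that meets $\Lambda$, and let $X$ be its part from the first visit on.
The walk visits $\Lambda$ finitely often, so telescoping gives
\begin{align}
 D_wH_\Lambda(\II)&=\sum_{n\ge0}\1_\Lambda(X_n)\,
 \delta_{X_n}H_\Lambda\bigl(\II\cup X[n+1,\infty)\bigr),\label{e:tele}\\
 D_wL_1(\1_\Lambda)&=\sum_{n\ge0}\1_\Lambda(X_n)\,
 g_0\1\{X_n\notin X[n+1,\infty)\}.\notag
\end{align}
Put $Z=D_wF$. By \eqref{e:sg2} with $m=1$,
\[
 \operatorname{Var}F\le u\capa(\Lambda)\sup_yE_yZ^2.
\]
Since $|Z|\lesssim T_\Lambda$, we have $E_y|Z|^3\lesssim N^6$ by \eqref{e:time}.
Also $(E_yZ^2)^2\le E_y|Z|\,E_y|Z|^3$. It is therefore enough to prove
\begin{equation}\label{e:goal1}
 \sup_yE_y|Z|=o(N^2).
\end{equation}

Define
\[
 \xi_n=\delta H\bigl((\II\cup X[n+1,\infty))-X_n\bigr)
 -a\,g_0\1\{X_n\notin X[n+1,\infty)\}.
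\]
These variables are bounded. They are centred, because the probability of never
returning is $1/g_0$. Given $X_0,\dots,X_n$, the sequence $(\xi_{n+k})_{k\ge0}$ has
the law of $(\xi_k)_{k\ge0}$ under $E_0$, by translation invariance. Each $\xi_n$ is
the same function of $\II-X_n$ and of the steps after time $n$. The law of $\II$ is
ergodic and the steps generate $\ZZ^d$, so this skew product is ergodic by
Kakutani's random ergodic theorem \cite{Kak51}. Consequently
\[
 \gamma_\ell:=E_0\Bigl|\frac1\ell\sum_{k<\ell}\xi_k\Bigr|\longrightarrow0
 \qquad(\ell\to\infty).
\]
Definition~\ref{def:stab} and dominated convergence also give
\[
 \eta_\ell:=\sup_{\Lambda':\,\dist(0,\Lambda'^c)>\ell}
 E_0\bigl|(\delta_0H_{\Lambda'}-\delta H)(\II\cup X[1,\infty))\bigr|
 \longrightarrow0.
\]

Let $\partial_\ell$ be the set of sites within distance $\ell$ of both $\Lambda$ and
$\Lambda^c$. Conditioning the $n$-th term on $X_0,\dots,X_n$, we obtain
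\[
 E_y\Bigl|Z-\sum_n\1_\Lambda(X_n)\xi_n\Bigr|
 \lesssim\eta_\ell\,E_yT_\Lambda+E_yT_{\partial_\ell}.
\]
If $k<\ell$, then $\1_\Lambda(X_{n+k})=\1_\Lambda(X_n)$ unless
$X_n\in\partial_\ell$. Shifting the summation index therefore gives
\[
 \Bigl|\sum_n\1_\Lambda(X_n)\xi_n
 -\sum_n\1_\Lambda(X_n)\frac1\ell\sum_{k<\ell}\xi_{n+k}\Bigr|
 \lesssim\ell+T_{\partial_\ell}.
\]
By the same conditioning, the second sum has $L^1$ norm at most
$\gamma_\ell E_yT_\Lambda$. Since $|\partial_\ell|\lesssim\ell N^{d-1}$ for
$N\ge\ell$, estimate \eqref{e:time} yields
\[
 \sup_yE_y|Z|\lesssim(\eta_\ell+\gamma_\ell)N^2+\ell+(\ell N^{d-1})^{2/d}.
\]
Divide by $N^2$, and let $N\to\infty$ and then $\ell\to\infty$. This proves
\eqref{e:goal1}, and hence \eqref{e:goal}.\qed

\subsection{Clusters and cycles}

Teixeira \cite{Tei09} proved that, for every $u>0$, the set $\VV$ has almost surely
at most one infinite component. We need a related statement when half of an extra
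path has been removed.

\begin{lem}\label{lem:unique}
Let $u>0$, and let $X$ be a walk from $0$ independent of $\VV$. The following event
has probability zero: $0\in\VV\setminus X[1,\infty)$, and $0$ is adjacent to two
distinct infinite components of $\VV\setminus X[0,\infty)$.
\end{lem}

\begin{proof}
Extend $X$ to negative times by an independent walk. Put
$W_n=\VV\setminus X[n,\infty)$ and $W=\VV\setminus X(\ZZ)$.

Decompose the negative half at its last visit to $0$ and reverse its excursions
from $0$. This shows that the law of the two-sided walk, modulo time shift, has a
density with respect to $\nu$, namely the number of visits to $0$. By the Mecke
formula \cite[Theorem~4.1]{LP18}, a null event for $\omega$ is also null for
$\omega+\delta_w$, for $\nu$-almost every $w$. Hence $W$ has at most one infinite
component.

Let $\mathcal E_n$ be the event that $X_n\in W_{n+1}$ and that $X_n$ is adjacent to
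two infinite components of $W_n$. Its probability $q$ does not depend on $n$. We
must show that $q=0$. Fix an integer $T\ge1$. For $0\le n\le T$, let $m_n$ be the
number of infinite components of $W_n$ at distance at most $1$ from
$\{X_0,\dots,X_{T-1}\}$.

If $X_n$ lies in an infinite component of $W_{n+1}$, its removal leaves at least one
infinite component adjacent to $X_n$. On $\mathcal E_n$ it leaves at least two. The
other components do not change. Thus $m_n\ge m_{n+1}+\1_{\mathcal E_n}$ for $n<T$,
and the mean of $m_0$ is at least $qT$.

For an upper bound, consider the neighbours $z$ of $X_n$ whose component in $W$ is
finite or empty. Let $S_n$ consist of these sites and the outer boundaries of their
components. It is a finite set. At most one component counted by $m_0$ contains an
infinite component of $W$. Every other one contains such a site $z$ for some
$0\le n<T$. Since the component of $z$ in $W_0$ is infinite, $X(-\infty,0)$ must
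meet $S_n$. By stationarity,
\[
 qT\le1+2d\sum_{n<T}\PP\bigl(X(-\infty,-n)\cap S_0\ne\emptyset\bigr).
\]
The summand tends to zero by transience, so $q=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $H_\Lambda(A)$ be the number of components of $\Lambda\setminus A$. If $0\in A$,
then $\delta_0H_\Lambda(A)=0$. If $0\in\Lambda\setminus A$, then
$\delta_0H_\Lambda(A)=j_\Lambda-1$, where $j_\Lambda\le2d$ counts the components of
$\Lambda\setminus(A\cup\{0\})$ adjacent to $0$. Any connection between two
neighbours of $0$ uses finitely many sites. So $j_\Lambda$ eventually equals the
corresponding number $j$ in $\ZZ^d$. Thus $H$ is stabilising, and
Theorem~\ref{thm:stab} applies to $K_N$.

Next we identify $a_H$. We have $\sum_ye_\Lambda(y)g(y-z)=1$ for $z\in\Lambda$. By
Lemma~\ref{lem:coef} and \eqref{e:tele},
\[
 \frac d{du}\E_uK_N=\sum_{z\in\Lambda_N}\E_u\otimes E_z
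 \bigl[\delta_zH_{\Lambda_N}(\II\cup X[1,\infty))\bigr].
\]
After division by $N^d$, this converges boundedly to $a_H(u)$. Also
$N^{-d}\E_uK_N\to\kappa(u)$, because only $O(N^{d-1})$ clusters meet the boundary of
$\Lambda_N$. Hence $\kappa(u)=\int_0^ua_H(v)\,dv$.

In the product topology, $\delta H$ is continuous at every $A$ containing $0$. It is
also continuous at every $A$ for which at most one of the $j$ components is
infinite. By Lemma~\ref{lem:unique}, it is almost surely continuous at
$\II\cup X[1,\infty)$. The law of $\II$ depends weakly continuously on $u$.
Therefore $a_H$ is continuous on $(0,\infty)$, and $\kappa'=a_H$.

The number of independent cycles is stabilising as well. If $0\notin A$ and $0$ has
$k$ neighbours outside $A$, its limiting increment is $j-k\le0$. This is strictly
negative when $A$ misses a unit square with a corner at $0$. That event has positive
probability for $A=\II\cup X[1,\infty)$. The coefficient in Theorem~\ref{thm:stab}
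is therefore negative at every level.
\end{proof}

\section{Sharpness of the remainder bound}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $c_1=\capa\{0\}$ and $c_2=\capa\{0,e\}$, so that $c_1<c_2$. Since
$\PP(K\subset\VV)=e^{-u\capa(K)}$, we have $\E_uf_0=e^{-c_1u}-e^{-c_2u}$. At
$u=\log(c_2/c_1)/(c_2-c_1)$, this gives
\[
 a_1(f)=0,\qquad a_2(f)=c_1(c_1-c_2)e^{-c_1u}<0.
\]
By Theorem~\ref{thm:main}(iii),
\[
 N^{-2}\sum_{x\in\Lambda_N}(f_x-\E f_0)\xrightarrow{\rm law}
 u\,a_2(f)\int_{[0,1]^3}\wick{\Phi^2}.
\]
The limit is not Gaussian, since its third cumulant is
\[
 8u^3a_2(f)^3\iiint_{([0,1]^3)^3}G(y_1-y_2)G(y_2-y_3)G(y_3-y_1)\,dy_1\,dy_2\,dy_3<0.
\]
In particular the limit is nonzero. By Fatou's lemma,
$\|\br{\Phi_N^f,\1_{[0,1)^3}}\|_2\gtrsim N^{-1/2}$ for large $N$.
\end{proof}

\begin{thebibliography}{DGRST23}

\bibitem[BR84]{BR84} T.~Brox and H.~Rost. Equilibrium fluctuations of stochastic
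particle systems: the role of conserved quantities. \emph{Ann. Probab.} 12 (1984).

\bibitem[CG84]{CG84} J.~T. Cox and G.~Grimmett. Central limit theorems for
associated random variables and the percolation model. \emph{Ann. Probab.} 12
(1984).

\bibitem[DM79]{DM79} R.~L. Dobrushin and P.~Major. Non-central limit theorems for
non-linear functionals of Gaussian fields. \emph{Z. Wahrsch. Verw. Gebiete} 50
(1979).

\bibitem[DGRST23]{DGRST23} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez, F.~Severo
and A.~Teixeira. Phase transition for the vacant set of random walk and random
interlacements. arXiv preprint (2023).

\bibitem[FM17]{FM17} M.~Furlan and J.-C. Mourrat. A tightness criterion for random
fields, with application to the Ising model. \emph{Electron. J. Probab.} 22 (2017).

\bibitem[GRS25]{GRS25} S.~Goswami, P.-F. Rodriguez and Y.~Shulzhenko. Strong local
uniqueness for the vacant set of random interlacements. arXiv preprint (2025). See
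also the companion preprint, Sharp connectivity bounds for the vacant set of random
interlacements (2025).

\bibitem[Kak51]{Kak51} S.~Kakutani. Random ergodic theorems and Markoff processes
with a stable distribution. \emph{Proc. Second Berkeley Symp. Math. Statist.
Probab.} (1951).

\bibitem[KW25]{KW25} F.~Kong and H.~Wang. A functional Breuer--Major theorem with
Poisson noise and a sharp regularity condition. arXiv preprint (2025).

\bibitem[KWX24]{KWX24} F.~Kong, H.~Wang and W.~Xu. Hairer--Quastel universality for
KPZ: polynomial smoothing mechanisms, general nonlinearities and Poisson noise.
arXiv preprint (2024).

\bibitem[LP18]{LP18} G.~Last and M.~Penrose. \emph{Lectures on the Poisson
Process}. Cambridge University Press (2018).

\bibitem[LL10]{LL10} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern
Introduction}. Cambridge University Press (2010).

\bibitem[MM25]{MM25} M.~McAuley and S.~Muirhead. Limit theorems for the number of
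sign and level-set clusters of the Gaussian free field. arXiv preprint (2025).

\bibitem[PSTU10]{PSTU10} G.~Peccati, J.~L. Sol\'e, M.~S. Taqqu and F.~Utzet. Stein's
method and normal approximation of Poisson functionals. \emph{Ann. Probab.} 38
(2010).

\bibitem[Pen01]{Pen01} M.~D. Penrose. A central limit theorem with applications to
percolation, epidemics and Boolean models. \emph{Ann. Probab.} 29 (2001).

\bibitem[SS09]{SS09} V.~Sidoravicius and A.-S. Sznitman. Percolation for the vacant
set of random interlacements. \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem[Szn10]{Szn10} A.-S. Sznitman. Vacant set of random interlacements and
percolation. \emph{Ann. of Math.} 171 (2010).

\bibitem[Szn13]{Szn13} A.-S. Sznitman. On scaling limits and Brownian
interlacements. \emph{Bull. Braz. Math. Soc.} 44 (2013).

\bibitem[Taq79]{Taq79} M.~S. Taqqu. Convergence of integrated processes of arbitrary
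Hermite rank. \emph{Z. Wahrsch. Verw. Gebiete} 50 (1979).

\bibitem[Tei09]{Tei09} A.~Teixeira. On the uniqueness of the infinite cluster of the
vacant set of random interlacements. \emph{Ann. Appl. Probab.} 19 (2009).

\bibitem[Zha01]{Zha01} Y.~Zhang. A martingale approach in the study of percolation
clusters on the $\ZZ^d$ lattice. \emph{J. Theoret. Probab.} 14 (2001).

\end{thebibliography}
\end{document}
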